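\documentclass[11pt,leqno]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pp}{Proposition}
\renewcommand{\thepp}{A\arabic{pp}}

\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\newcommand{\n}{\noindent}
\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wh}{\widehat}

\begin{document}

\title{The operator Hilbert space and the flow of weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the von Neumann algebras $M$ whose predual contains the operator
Hilbert space $OH$ completely isomorphically. They are those whose flow of
weights has an invariant normal state, or equivalently those having a corner
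that contains the injective factor of type III$_1$ with a normal conditional
expectation. In particular, there are factors of type III whose predual does
not contain $OH$.

The same condition governs the embeddings between non-commutative $L_p$-spaces
with different exponents. Let $1\le p<2$. If the condition holds, $L_p(M)$
contains every separable hyperfinite $L_q$-space with $p\le q\le 2$. If it fails,
$L_p(M)$ has no infinite dimensional subspace in common with any non-commutative
$L_q$-space with $p<q<p'$. For $p\ne q$, this decides exactly when a separable
hyperfinite $L_q$-space embeds into a given $L_p(M)$.

We also show that the embedding into $M_*$ of duals of subspaces of $R\oplus C$
is controlled by the return times of the flow. This extends Pisier's
classification in the semifinite case, and shows that his list of seven spaces
remains complete for certain factors of type III. The appendix derives the
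sufficiency of our condition from work of Haagerup--Musat and Junge--Parcet.
\end{abstract}

\section*{Introduction}

In the category of operator spaces, the part of $\ell_2$ is played by Pisier's
space $OH$ \cite{P1}. It is the midpoint of the interpolation scale
$(C,R)_\theta$ that joins the column and row Hilbert spaces. The part of the
Lebesgue spaces is played by the spaces $L_p(M)$ over von Neumann algebras $M$,
with their natural operator space structure \cite{P2}. Throughout this paper,
``embeds'' means ``embeds completely isomorphically''.

For Banach spaces there is a familiar alternative. If a measure $\mu$ is not
purely atomic, then $L_1(\mu)$ contains $L_q[0,1]$ for all $1\le q\le2$
\cite{BDK}. If it is purely atomic, then $L_1(\mu)$ has no infinite dimensional
reflexive subspace. Thus the presence of $\ell_2$ decides everything. Our aim is
to prove the corresponding alternative for operator spaces.

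Junge \cite{J1} discovered that $OH$ embeds into the predual $M_*$ of some von
Neumann algebra. A shorter proof is in \cite{P4}, and $M$ can be taken to be the
injective factor $R_\infty$ of type III$_1$ \cite{J2,HM1}. Xu \cite{X} and
Junge--Parcet \cite{JP} then embedded $L_q$ into $L_p$ for $1\le p<q\le 2$. In
the other direction, Pisier showed that $M$ cannot be semifinite if $M_*$
contains $OH$ \cite{P3} or $(C,R)_\theta$ with $0<\theta<1$ \cite{P4}. See
\cite{X} and \cite[Theorem D]{JP} for other exponents and for $\ell_q$. Pisier
also found all the subspaces $S\subset R\oplus C$ such that $S^*$ embeds into a
semifinite predual \cite[Theorem 6]{P4}.

The work closest to ours is that of Haagerup and Musat \cite{HM2}. For a factor
$M$ of type III with separable predual, they proved that an invariant normal
state on the flow of weights produces a copy of $R_\infty$ in $M$ with a normal
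conditional expectation. Hence it produces a copy of $OH$ in $M_*$. For injective
$M$, they showed that such a state exists if and only if $M_*$ is completely
isomorphic to $(R_\infty)_*$. Their converse starts from a completely
complemented copy of the whole of $(R_\infty)_*$. The recent Banach space results
of \cite{HuS,GHZ}, which separate type III spaces from semifinite ones and from
each other, also compare whole $L_p$-spaces with the same exponent. As far as we
know, semifiniteness has remained the only known obstruction to embedding $OH$
into a predual.

We prove (Theorem \ref{main}) that the condition of Haagerup and Musat is
necessary. So a single copy of $OH$ in $M_*$ forces $M$ to contain $R_\infty$,
and $R_\infty$ is the smallest algebra for which Junge's theorem holds. Moreover,
$OH$ may be replaced by any infinite dimensional subspace of a quotient of a
non-commutative $L_q$-space, and $M_*$ by $L_p(M)$, provided $p<q<p'$. This gives
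the alternative we were after, and solves the embedding problem for hyperfinite
$L_q$-spaces into arbitrary $L_p$-spaces when $p\neq q$ (Corollary \ref{lindim}).
We then turn to subspaces of $R\oplus C$ (Theorem \ref{graph}).

The proof attaches to each matrix with entries in $L_p(M)$ a finite measure on
the flow of weights, by a construction of Haagerup and St\o rmer \cite{HS}. As in
\cite{P3,P4}, an embedding is tested on columns. We choose one column of each
length $n$ by maximizing a determinant, in the manner of Lewis \cite{L}. Stacking
these columns shows that their measures are uniformly integrable. Amplifying them
to a common height and placing them side by side shows that the measures are
still uniformly integrable after the $n$-th one has been moved by the flow for a
time $\log n$. This much recurrence forces an invariant measure.

\medskip

We refer to \cite{P2,PX} for non-commutative $L_p$-spaces and to \cite{T} for
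modular theory. If $x$ is a finite rectangular matrix with entries in an operator
space $X$, then $\|x\|_p$ is its norm in $S_p[X]$. For a linear map $u$ on $X$,
$ux$ is obtained by applying $u$ entrywise. The following facts are in
\cite[Chapter 1]{P2}. The norms $\|\cdot\|_p$ are compatible with subspaces and
quotients. For any fixed $p$, a map $u$ is an embedding if and only if $\|ux\|_p$
and $\|x\|_p$ are equivalent, uniformly in the size of $x$. Block diagonal
matrices satisfy $\|x\oplus y\|_p^p=\|x\|_p^p+\|y\|_p^p$. Finally, if
$1\le p<q\le\infty$ and $r$ is defined by
\begin{equation}\label{r}
\frac1p=\frac1q+\frac2r,
\end{equation}
then
\begin{equation}\label{fact}
\|x\|_p=\inf\{\|a\|_r\,\|y\|_q\,\|b\|_r\ \mid\ x=ayb\},
\end{equation}
where $a,b$ are scalar matrices. (For $q=\infty$ this is \cite[Theorem 1.5]{P2}.
The general case follows by factoring $a$ and $b$.)

The structure of $L_p(M)$ is the one for which
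$S_p^n[L_p(M)]=L_p(M_n\otimes M)$ isometrically. In particular $\ell_2=OH$. With
this convention $L_1(M)$ is the opposite of $M_*$. The classes of spaces in
Theorem \ref{main} are stable under taking opposites, so for $p=1$ one may read
$M_*$ for $L_1(M)$.

\section*{Main Results}

Let $M$ be any von Neumann algebra, and let $\widetilde M$ be its crossed product
by a modular group. It carries a dual action $(\theta_s)_{s\in\bb R}$ and a trace
$\tau$ with $\tau\circ\theta_s=e^{-s}\tau$. The {\em flow of weights\/} \cite{CT}
is the restriction of $(\theta_s)$ to the center $Z$ of $\widetilde M$. The
predual $Z_*$ is a commutative $L_1$-space, and we use its lattice operations
$\vee,\wedge$. We write the flow multiplicatively:
\[
T_tg=g\circ\theta_{-\log t}\qquad(g\in Z_*,\ t>0).
\]
The maps $T_t$ are lattice isometries, $T_{tt'}=T_tT_{t'}$, and $t\mapsto T_tg$ is
norm continuous.

If $M$ is semifinite, then $Z=Z(M)\bar\otimes L_\infty(\bb R)$, the flow is
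translation, and there is no invariant normal state. If $M$ is a factor of type
III$_\lambda$ with $0<\lambda\le1$, there is one. Both cases occur in type
III$_0$, since every properly ergodic flow is the flow of weights of an injective
factor of that type \cite{K}.

\begin{thm}\label{main}
Let $1\le p<2$, let $p'$ be the conjugate exponent, and let $M$ be a von Neumann
algebra. The following are equivalent.
\begin{itemize}
\item[\rm(i)] $OH$ embeds into $L_p(M)$.
\item[\rm(ii)] For some $q$ with $p<q<p'$, some infinite dimensional subspace of
a quotient of a non-commutative $L_q$-space embeds into $L_p(M)$.
\item[\rm(iii)] The flow of weights of $M$ has an invariant normal state.
\item[\rm(iv)] For some nonzero projection $e\in M$, there is a faithful normal
conditional expectation from $eMe$ onto a subfactor isomorphic to $R_\infty$.
\item[\rm(v)] $L_q(N)$ embeds into $L_p(M)$ whenever $p\le q\le2$ and $N$ is
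injective with separable predual.
\end{itemize}
\end{thm}

Thus for $p=1$, any one of the spaces $(C,R)_\theta$ $(0<\theta<1)$, $\ell_q$ or
$S_q$ $(1<q\le2)$ can take the place of $OH$ in (i). The range of $q$ in (ii) is
sharp, because the column space of $S_p$ is the row space of $S_{p'}$.

\begin{cor}\label{lindim}
Let $1\le p,q<\infty$ with $p\ne q$. Let $N$ be an infinite dimensional injective
von Neumann algebra with separable predual, and let $M$ be arbitrary. Then
$L_q(N)$ embeds into $L_p(M)$ if and only if $p<q\le2$ and the flow of weights of
$M$ has an invariant normal state.
\end{cor}

\begin{cor}\label{inj}
Let $M$ be an injective factor with separable predual. Then $OH$ embeds into
$M_*$ if and only if $M_*$ is completely isomorphic to $(R_\infty)_*$. There are
such factors of type {\rm III} for which $OH$ does not embed into $M_*$.
\end{cor}

The new implication in Theorem \ref{main} is (ii) $\Rightarrow$ (iii). We prepare
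its proof with three lemmas.

Recall that $L_p(M)$ consists of the $\tau$-measurable operators $x$ such that
$\theta_s(x)=e^{-s/p}x$, and that
\begin{equation}\label{haag}
\|x\|_p^p=\tau\big(1_{(1,\infty)}(|x|)\big).
\end{equation}
For matrices we use the algebra $M_n\otimes\widetilde M$, whose center is again
$Z$, and we still write $\tau$ for its trace $\mathrm{Tr}\otimes\tau$.
Rectangular matrices are completed by zeros. If $x$ is a matrix of
$\tau$-measurable operators and the right side of \eqref{haag} is finite, we
define $\wh x\in Z_*^+$ by
\[
\wh x(z)=\tau\big(z\,1_{(1,\infty)}(|x|)\big).
\]
For $x\in L_1(M)_+$ this is the functional introduced in \cite{HS}. Note that
$\wh x=0$ if $x$ is a contraction.

\begin{lem}\label{hat}
\begin{itemize}
\item[\rm(a)] We have $\wh{x\oplus y}=\wh x+\wh y$ and $\wh{xy}\le\wh x+\wh y$.
In particular $\wh{axb}\le\wh x$ for contractions $a,b$, and $\wh x\le\wh y$
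whenever $x$ is a submatrix of $y$.
\item[\rm(b)] If $x$ has entries in $L_p(M)$ and $t>0$, then
$\|\wh x\|=\|x\|_p^p$ and
\[
\wh{t^{-1/p}x}=t^{-1}\,T_t\wh x .
\]
\end{itemize}
\end{lem}

\begin{proof}
The formula for $x\oplus y$ is clear. The generalized singular numbers satisfy
$\mu_{s+t}(xy)\le\mu_s(x)\mu_t(y)$ \cite[Lemma 2.5]{FK}, and $\mu_s(x)\le1$ if and
only if $\wh x(1)\le s$. Hence $\wh{xy}(1)\le\wh x(1)+\wh y(1)$. Applying this to
$zx$ and $zy$, for each projection $z\in Z$, we obtain (a).

The first assertion in (b) is \eqref{haag}. For the second, put $s=\log t$ and
$f=1_{(1,\infty)}(|x|)$. Since $t^{-1/p}x=\theta_s(x)$, we have
\[
\wh{t^{-1/p}x}\,(z)=\tau\big(z\,\theta_s(f)\big)
=e^{-s}\tau\big(\theta_{-s}(z)f\big).\qedhere
\]
\end{proof}

The next lemma is a standard exhaustion argument.

\begin{lem}\label{absorb}
Let $\cl G\subset Z_*^+$. Assume that there are $K$ and $\kappa<1$ such that
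$\|g_1\vee\cdots\vee g_m\|\le Km^\kappa$ for all $m$ and all
$g_1,\ldots,g_m\in\cl G$. Then for each $\vp>0$ there is $g\in Z_*^+$ with
$\|(h-g)_+\|\le\vp$ for all $h\in\cl G$.
\end{lem}

\begin{proof}
Otherwise we can choose $g_1,g_2,\ldots$ in $\cl G$ successively so that
$\|(g_m-g_1\vee\cdots\vee g_{m-1})_+\|>\vp$. Then
$m\vp<\|g_1\vee\cdots\vee g_m\|\le Km^\kappa$ for all $m$, which is absurd.
\end{proof}

We now select the columns on which an embedding will be tested. They are columns
for which the infimum in \eqref{fact} is attained when $a$ is the identity.

\begin{lem}\label{lewis}
Let $p,q,r$ be as in \eqref{r}, and let $X$ be an operator space of dimension at
least $n$. There is a column $y$ of length $n$, with entries in $X$, such that
$\|y\|_q=1$ and $\|y\|_p=n^{1/r}$.
\end{lem}

\begin{proof}
We may assume $\dim X=n$. Fix a basis of $X$. For a column $y$ of length $n$, let
$\det y$ be the determinant of its $n$ entries in this basis. Choose $y$ so as to
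maximize $|\det y|$ subject to $\|y\|_q=1$. Then $\det y\ne0$, and
$\|y\|_p\le n^{1/r}$ by \eqref{fact}.

Consider any factorization $y=azb$ as in \eqref{fact}. Write $a=a_0v$, where
$a_0=(aa^*)^{1/2}\in M_n$ and $v$ is a contraction. Then $y=a_0y'$, where
$y'=vzb$ is a column of length $n$ with $\|y'\|_q\le\|z\|_q\|b\|_r$. By
maximality,
\[
|\det y|=\det a_0\;|\det y'|\le\det a_0\;\|y'\|_q^n\;|\det y| .
\]
The arithmetic-geometric mean inequality now gives
\[
1\le(\det a_0)^{1/n}\|y'\|_q\le n^{-1/r}\|a\|_r\|z\|_q\|b\|_r .
\]
Hence $\|y\|_p\ge n^{1/r}$.
\end{proof}

Here is the main step.

\begin{pro}\label{key}
Let $1\le p<q<\infty$, let $r$ be given by \eqref{r}, and let $\gamma$ satisfy
\begin{equation}\label{gamma}
\gamma+\frac1r<\frac1p .
\end{equation}
Let $X$ be an infinite dimensional operator space. Assume that for some $K$, and
for all matrices $y_1,\ldots,y_m$ over $X$ with $\|y_j\|_q\le1$, we have
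\begin{equation}\label{block}
\big\|\,(y_1\ \cdots\ y_m)\,\big\|_q\le Km^\gamma
\qquad\text{and}\qquad
\left\|\begin{pmatrix}y_1\\ \vdots\\ y_m\end{pmatrix}\right\|_q\le Km^\gamma
\end{equation}
whenever the block matrix in question is defined. If $X$ embeds into $L_p(M)$,
then there is $g\in Z_*^+$ such that
\begin{equation}\label{return}
\inf_{n\ge1}\|g\wedge T_ng\|>0 .
\end{equation}
\end{pro}

\begin{proof}
Let $u\colon X\to L_p(M)$ and $\delta>0$ be such that
$\delta\|x\|_p^p\le\|ux\|_p^p\le\|x\|_p^p$ for all matrices $x$ over $X$. For each
$n$, let $y_n$ be the column given by Lemma \ref{lewis}, and put
\[
x_n=n^{-1/r}y_n,\qquad g_n=\wh{ux_n}.
\]
Then $\|x_n\|_p=1$, so $\|g_n\|\ge\delta$. Let $\kappa=p(\gamma+1/r)<1$. We claim
that for all integers $n_1,\ldots,n_m\ge1$,
\begin{align}
\|g_{n_1}\vee\cdots\vee g_{n_m}\|&\le K^pm^\kappa,\label{first}\\
\|T_{n_1}^{-1}g_{n_1}\vee\cdots\vee T_{n_m}^{-1}g_{n_m}\|&\le K^pm^\kappa.
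\label{second}
\end{align}

To prove \eqref{first}, let $x$ be the column obtained by stacking
$x_{n_1},\ldots,x_{n_m}$, and let $y$ be obtained in the same way from
$y_{n_1},\ldots,y_{n_m}$. Then $x=ay$ with $a=\bigoplus_jn_j^{-1/r}I_{n_j}$, and
$\|a\|_r=m^{1/r}$. By \eqref{fact} and \eqref{block},
$\|x\|_p\le Km^{\gamma+1/r}$. By Lemma \ref{hat}, the functional $\wh{ux}$
dominates each $g_{n_j}$ and has norm at most $K^pm^\kappa$.

To prove \eqref{second}, let $L=n_1\cdots n_m$ and $k_j=L/n_j$. Let $x'_j$ be the
direct sum of $k_j$ copies of $k_j^{-1/p}x_{n_j}$, and let $y'_j$ be the direct
sum of $k_j$ copies of $k_j^{-1/q}y_{n_j}$. Both are $L\times k_j$ matrices. We
have $\|y'_j\|_q=1$, and by \eqref{r}
\[
x'_j=L^{-1/r}\,y'_j\,k_j^{-1/r}.
\]
Since all these matrices have $L$ rows, we can form
\[
x'=(x'_1\ \cdots\ x'_m)
=\big(L^{-1/r}I_L\big)\,(y'_1\ \cdots\ y'_m)\,
\Big(\bigoplus\nolimits_jk_j^{-1/r}I_{k_j}\Big).
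\]
The two scalar factors have $r$-norms $1$ and $m^{1/r}$. Hence
$\|x'\|_p\le Km^{\gamma+1/r}$. On the other hand, Lemma \ref{hat} gives
\[
\wh{ux'}\ge\wh{ux'_j}=T_{k_j}g_{n_j}=T_L\big(T_{n_j}^{-1}g_{n_j}\big).
\]
As $T_L$ is a lattice isometry that does not depend on $j$, \eqref{second}
follows.

Now apply Lemma \ref{absorb} to $\{g_n\}$ and to $\{T_n^{-1}g_n\}$, and add the
two functionals obtained. We get $g\in Z_*^+$ such that for all $n$
\[
\|(g_n-g)_+\|\le\delta/4\qquad\text{and}\qquad\|(g_n-T_ng)_+\|\le\delta/4 .
\]
Since $g_n\le g\wedge T_ng+(g_n-g)_++(g_n-T_ng)_+$, we conclude that
$\|g\wedge T_ng\|\ge\delta/2$.
\end{proof}

The last ingredient is a variant of the Hajian--Kakutani criterion \cite{HK} for
the existence of a finite invariant measure.

\begin{lem}\label{ergodic}
If \eqref{return} holds for some $g\in Z_*^+$, then the flow has an invariant
normal state.
\end{lem}

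\begin{proof}
Let $(U_t)_{t>0}$ be the strongly continuous unitary group on $L_2(Z)$ that
implements the flow, so that $U_th^{1/2}=(T_th)^{1/2}$ for $h\in Z_*^+$. Let
$\zeta=g^{1/2}$, and let $c>0$ be the infimum in \eqref{return}. For every integer
$n$ we have $\langle U_n\zeta,\zeta\rangle\ge\|g\wedge T_ng\|\ge c$. Since
$t/\lfloor t\rfloor\to1$, strong continuity gives
$\liminf_{t\to\infty}\langle U_t\zeta,\zeta\rangle\ge c$. By the mean ergodic
theorem, the averages $L^{-1}\int_0^LU_{e^s}\zeta\,ds$ converge to an invariant
vector $\eta$, and $\langle\eta,\zeta\rangle\ge c$. The vector state of
$\eta/\|\eta\|$ is normal and invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications (v) $\Rightarrow$ (i) $\Rightarrow$ (ii) follow by taking $q=2$.
The implications (iii) $\Rightarrow$ (iv) $\Rightarrow$ (v) are Propositions
\ref{A1} and \ref{A2} in the appendix.

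Assume (ii), and let $X$ be the space in question. For matrices with entries in a
non-commutative $L_q$-space,
\[
\|(y_1\ \cdots\ y_m)\|_q^2=\Big\|\sum y_jy_j^*\Big\|_{q/2}.
\]
We use the triangle inequality if $q\ge2$, and the subadditivity of
$\|\cdot\|_{q/2}^{q/2}$ \cite[Theorem 4.9]{FK} if $q\le2$. Block columns are
treated in the same way. This gives \eqref{block} with $K=1$ and
$\gamma=\max(1/q,1/2)$. These inequalities pass to quotients and subspaces, so
they hold in $X$.

If $q\le2$, then $\gamma+1/r=1/p-1/r$. If $q\ge2$, then
\[
\gamma+\frac1r=\frac1p-\frac12\Big(\frac1q-\frac1{p'}\Big).
\]
In both cases \eqref{gamma} holds. Proposition \ref{key} and Lemma \ref{ergodic}
yield (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{lindim}]
In view of Theorem \ref{main}, we need only see that an embedding forces
$p<q\le2$. The space $L_q(N)$ contains $\ell_q$. If $p\le2$, then $L_p(M)$ has
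type $p$ and cotype $2$ \cite{PX}, so $p<q\le2$. If $p>2$, each subspace of
$L_p(M)$ is isomorphic to a Hilbert space or contains $\ell_p$ \cite{RX}, so
$q=2$. But $OH$ does not embed into $L_p(M)$ for $p>2$, by an argument of Junge
given in the final remark of \cite{P4}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inj}]
If $OH$ embeds into $M_*$, then (iii) holds. So $M$ is of type III, and $M_*$ is
completely isomorphic to $(R_\infty)_*$ by \cite[Theorem 1.2]{HM2}. The converse
is clear. For the last assertion, take the injective factor associated with a
properly ergodic flow that preserves an infinite $\sigma$-finite measure.
\end{proof}

\begin{rk}
Proposition \ref{key} is not limited to $L_q$-spaces. In every operator space
$Y$, interpolation between $S_1[Y]$ and $S_\infty[Y]$ gives \eqref{block} with
$q=2$ and $\gamma=3/4$. In $OH$ it holds with $\gamma=1/2$. Hence it holds in
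$(Y,OH)_\theta$ with $\gamma=(3-\theta)/4$, and this satisfies \eqref{gamma} for
$p=1$. So if (iii) fails, no infinite dimensional subspace of a quotient of any
space $(Y,OH)_\theta$ with $0<\theta<1$ embeds into $M_*$.
\end{rk}

\begin{rk}
The obstruction is not a local one. The finite dimensional spaces $OH_n$ embed
uniformly into the trace class (see \cite{J1,P4}). In the above proof it is
essential that the columns of all lengths come from one embedding.
\end{rk}

We now consider a closed subspace $S\subset R\oplus C$ and ask when $S^*$ embeds.
By Xu's decomposition (see \cite{P4,X}), $S$ is completely isomorphic to the
direct sum of a row space, a column space and the graph of a positive injective
operator. After rounding the spectrum of this operator, the graph becomes
\[
G(\xi)=\overline{\operatorname{span}}\{e_{1i}\oplus\xi_ie_{i1}\}\subset R\oplus C
\]
for a finite or infinite sequence $\xi=(\xi_i)$ of positive numbers. Row and
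column spaces embed into every properly infinite predual, so only $G(\xi)^*$
matters.

Let us call $\Gamma\subset(0,\infty)$ a {\em return set\/} for $M$ if there is
$g\in Z_*^+$ such that
\[
\inf_{t\in\Gamma}\|g\wedge T_tg\|>0 .
\]
By Lemma \ref{ergodic}, condition (iii) says that $(0,\infty)$ is a return set.
Return sets are stable under finite unions and under $t\mapsto1/t$. If $\Gamma$
is a return set, so is $[\frac12,2]\cdot\Gamma$. Indeed,
$g'=\int e^{-|s|}T_{e^s}g\,ds$ satisfies $T_vg'\ge g'/2$ for $\frac12\le v\le2$,
whence $\|g'\wedge T_{vt}g'\|\ge\|g\wedge T_tg\|$.

We say that the flow is {\em measure preserving\/} if it leaves invariant a
faithful normal semifinite trace on $Z$. This covers all semifinite algebras, all
factors of type III$_\lambda$ with $\lambda>0$, and many factors of type III$_0$.

\begin{thm}\label{graph}
Let $M$ be properly infinite, and consider the following conditions.
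\begin{itemize}
\item[\rm(a)] $G(\xi)^*$ embeds into the predual of
$L_\infty[0,1]\bar\otimes M$.
\item[\rm(b)] There is a return set $\Gamma$ for $M$ such that
\[
\sum_{i\colon\ \xi_i^2\notin\Gamma}\min(\xi_i^2,\xi_i^{-2})<\infty .
\]
\end{itemize}
Then {\rm(b)} implies {\rm(a)}. The two are equivalent if the flow of weights is
measure preserving. They are also equivalent, for any flow, if each value of the
sequence $\xi$ occurs infinitely often.
\end{thm}

The factor $L_\infty[0,1]$ can be dropped when $M$ tensorially absorbs the
hyperfinite II$_1$ factor, for instance when $M$ is an injective factor of type
III with separable predual.

Here and in the appendix we need the main theorem of Haagerup and St\o rmer
\cite{HS}. It states that for $d,d'\in L_1(M)_+$,
\begin{equation}\label{HS}
\inf\{\|udu^*-d'\|_1\mid u\in M\text{ unitary}\}=\|\wh d-\wh{d'}\| .
\end{equation}
It also states that, when $M$ is of type III, every $\chi\in Z_*^+$ satisfying
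$\chi\circ\theta_s\ge e^{-s}\chi$ for all $s\ge0$ is of the form $\wh d$. We write
$\tr$ for the canonical functional on $L_1$.

\begin{proof}[Proof of Theorem \ref{graph}]
Let $N=L_\infty[0,1]\bar\otimes M$. We begin with some reductions. Suppose
$\xi_i^2=1/t_i$ with $t_i\ge1$. Then the norm of $S_1[G(\xi)^*]$ is given, on
finitely supported sequences $b=(b_i)$ of matrices, by
\begin{align*}
\tn b&=\sup\Big\{\Big|\sum\tr(a_i^*b_i)\Big|\ \Big|\
\Big\|\sum a_ia_i^*\Big\|\le1,\ \Big\|\sum t_i^{-1}a_i^*a_i\Big\|\le1\Big\}\\
&=\inf_{b_i=y_i+z_i}\Big\{\Big\|\Big(\sum y_iy_i^*\Big)^{1/2}\Big\|_1
+\Big\|\Big(\sum t_iz_i^*z_i\Big)^{1/2}\Big\|_1\Big\}.
\end{align*}
Up to scaling, an embedding into $L_1(N)$ is a sequence $(f_i)$ such that, for
some $c>0$ and all $b$,
\begin{equation}\label{emb}
c\,\tn b\le\Big\|\sum b_i\otimes f_i\Big\|_1\le\tn b .
\end{equation}

Replacing $f_i$ by $f_i^*$ exchanges rows and columns in \eqref{emb}. So does
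passing to the opposite operator space, and so does replacing $\xi$ by $1/\xi$
and rescaling the basis. Thus we need not distinguish $N_*$ from $L_1(N)$, nor
$\xi$ from $1/\xi$. Splitting the index set in two splits $G(\xi)^*$ as a direct
sum, and $L_1(N)\oplus L_1(N)$ embeds into $L_1(N)$. Finally, neither (a) nor (b)
is affected if each $\xi_i^2$ is changed by a factor of at most $2$. We may
therefore assume that $\xi_i^2=1/t_i$ with {\em integers\/} $t_i\ge1$.

\medskip

\n{\bf (a) $\Rightarrow$ (b).} This part does not use that $M$ is properly
infinite. Let $(f_i)$ satisfy \eqref{emb}. Call a finite set $I$ of indices
admissible if $1\le\sum_{i\in I}1/t_i\le2$.

\medskip

\n{\bf Claim.} There is $g\in Z_*^+$ such that for all admissible $I$
\begin{equation}\label{mix}
\Big\|g\wedge\sum_{i\in I}t_i^{-1}T_{t_i}g\Big\|\ge c/2 .
\end{equation}

The flow of weights of $N$ is $\mathrm{id}\otimes\theta_s$ on
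$L_\infty[0,1]\bar\otimes Z$, and \eqref{mix} survives restriction to
$1\otimes Z$. So it suffices to find $g$ for the flow of $N$.

For scalars $\beta_{ki}$, the row with entries $\sum_i\beta_{ki}f_i$ has norm at
most $(\sum|\beta_{ki}|^2)^{1/2}$, by \eqref{emb}. Pairing it with a column
$(a_k)$ over $N$, we get
\[
\sum_{k,i}|\tr(f_ia_k)|^2\le\Big\|\sum a_k^*a_k\Big\| .
\]
By \cite{ER} there is a state $\varphi$ on $N$ with
$|\tr(f_ia)|^2\le\varphi(a^*a)$ for all $i$ and $a$. We may replace $\varphi$ by
its normal part: apply the inequality to $ae_\alpha$, where $(e_\alpha)$ is a net
of projections increasing to $1$ on which the singular part vanishes. If
$d\in L_1(N)_+$ is the density of the normal part, then
$|\tr(f_ia)|\le\|ad^{1/2}\|_2$. Hence
\[
f_i=d^{1/2}\alpha_i\qquad\text{with}\qquad\|\alpha_i\|_2\le1 .
\]

For admissible $I$, let $x_I$ be the column $(f_i/t_i)_{i\in I}$, and let
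$\sigma=\sum_I1/t_i$. Taking $a_i=\sigma^{-1/2}e_{i1}$ in the definition of
$\tn\cdot$, we see that $\|\wh{x_I}\|=\|x_I\|_1\ge c$. On the other hand, the
second formula for $\tn\cdot$ shows that a stack of $m$ such columns has norm at
most $(2m)^{1/2}$. By Lemmas \ref{hat} and \ref{absorb}, there is $g_1$ with
\[
\|(\wh{x_I}-g_1)_+\|\le c/4\qquad\text{for all admissible }I.
\]
Next, let $\lambda=8/c$ and $g_2=\wh{\lambda d}$. We can write
$x_I=D^{1/2}\alpha$, where $D=\bigoplus_I\lambda d/t_i$ and $\alpha$ is the column
$((\lambda t_i)^{-1/2}\alpha_i)_{i\in I}$. Since $\wh{D^{1/2}}=\wh D$, Lemma
\ref{hat} gives
\[
\wh{x_I}\le\sum_{i\in I}t_i^{-1}T_{t_i}g_2+\wh\alpha,
\qquad\|\wh\alpha\|=\|\alpha\|_2^2\le2/\lambda=c/4 .
\]
So the Claim holds with $g=g_1+g_2$.

\medskip

If a value $t$ occurs infinitely often, take for $I$ a set of $t$ indices with
$t_i=t$. Then \eqref{mix} reads $\|g\wedge T_tg\|\ge c/2$. This proves (b) in the
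case of infinite multiplicity.

Now suppose that the flow is measure preserving, and identify elements of $Z_*$
with their densities for an invariant trace. Choose $L\ge1$ so that the
spectral projection $B$ of $g$ for $[1/L,L]$ satisfies $\|g(1-B)\|\le c/12$. As
$T_t(gB)\le L$ and $B\le Lg$, we have
\[
B\,T_t(gB)\le L^2\,(g\wedge T_tg).
\]
Therefore \eqref{mix} implies
\[
\frac c2\le\|g(1-B)\|+\sum_{i\in I}t_i^{-1}\|B\,T_{t_i}g\|
\le\frac c4+L^2\sum_{i\in I}t_i^{-1}\|g\wedge T_{t_i}g\| .
\]
Let $\Gamma=\{t\mid\|g\wedge T_tg\|\ge c/(8L^2)\}$. Then every admissible set
contains an index $i$ with $t_i\in\Gamma$. Since each $1/t_i$ is at most $1$,
this forces $\sum_{t_i\notin\Gamma}1/t_i\le1$, and (b) holds.

\medskip

\n{\bf (b) $\Rightarrow$ (a).} If $\sum1/t_i<\infty$, the second constraint in the
definition of $\tn b$ follows from the first, up to a constant. Then $G(\xi)^*$
is completely isomorphic to a space of rows in the trace class, and so it embeds
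into $L_1(M)$. We may thus assume that all the $t_i$ lie in a return set.

The functionals $\wh d$, $d\in L_1(M)_+$, form a set stable under addition,
because $M$ is properly infinite. Their supports have supremum $1$. Indeed, a
projection in $Z$ annihilated by all of them is orthogonal to the support of
every $d$. Consequently, for given $g\in Z_*^+$, the norm $\|(g-\wh d)_+\|$ can be
made arbitrarily small. So there are $d\in L_1(M)_+$ and $\delta>0$ such that
$\|\wh d\wedge T_{t_i}\wh d\|>\delta$ for all $i$. Put $A=\|d\|_1$.

Fix $i$ and write $t=t_i$. In $L_1(M_t\otimes M)$ consider $d\oplus0$ and
$D=t^{-1}I_t\otimes d$. By Lemma \ref{hat}, $\wh D=T_t\wh d$, so that
$\|\wh d-\wh D\|<2A-2\delta$. By \eqref{HS} and the Powers--St\o rmer inequality,
there is a unitary $u\in M_t\otimes M$ with
\[
\|u(d^{1/2}\oplus0)u^*-D^{1/2}\|_2^2<2A-2\delta .
\]
Let $(w_{ik})_{k\le t_i}$ be the first column of $u$. Then
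$\sum_kw_{ik}^*w_{ik}=1$ and $\sum_kw_{ik}w_{ik}^*\le t_i$. Expanding the square
above, we find
\begin{equation}\label{rho}
\rho_i:=t_i^{-1/2}\sum_k\tr\big(w_{ik}^*\,d^{1/2}w_{ik}\,d^{1/2}\big)>\delta .
\end{equation}
Let $(\vp_{ik})$ be independent Rademacher functions on $[0,1]$, and define
\[
f_i=\sum_k\vp_{ik}\otimes d^{1/2}w_{ik}\,d^{1/2}\in L_1(N).
\]

For the upper estimate, write $f_i=d^{1/2}\alpha_i=\beta_id^{1/2}$, with
$\alpha_i=\sum_k\vp_{ik}\otimes w_{ik}d^{1/2}$ and
$\beta_i=\sum_k\vp_{ik}\otimes d^{1/2}w_{ik}$. Both $(\alpha_i)$ and $(\beta_i)$
are orthogonal sequences in $L_2(N)$, with $\|\alpha_i\|_2^2=A$ and
$\|\beta_i\|_2^2\le t_iA$. For each positive invertible matrix $h$ of trace one,
H\"older's inequality gives
\[
\Big\|\sum b_i\otimes f_i\Big\|_1
\le\|h^{1/2}\otimes d^{1/2}\|_2\,\Big\|\sum h^{-1/2}b_i\otimes\alpha_i\Big\|_2
=A\Big(\tr h^{-1}\sum b_ib_i^*\Big)^{1/2}.
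\]
The infimum of the right side over $h$ is $A\|(\sum b_ib_i^*)^{1/2}\|_1$. Using
$(\beta_i)$ we get in the same way the bound
$A\|(\sum t_ib_i^*b_i)^{1/2}\|_1$. Hence $\|\sum b_i\otimes f_i\|_1\le A\tn b$.

For the lower estimate we use the non-commutative Khintchine inequality
\cite{LPP}. There is a universal $K$ such that, in any von Neumann algebra,
\[
\Big|\sum\tr(c_j^*x_j)\Big|\le K\Big\|\sum\vp_j\otimes x_j\Big\|_1
\quad\text{whenever}\quad\sum c_j^*c_j\le1,\ \ \sum c_jc_j^*\le1 .
\]
Let $(a_i)$ be as in the definition of $\tn b$. By \eqref{rho}, the operators
$c_{ik}=(\delta/\rho_i)\,t_i^{-1/2}a_i\otimes w_{ik}$ satisfy
\[
\sum c_{ik}^*c_{ik}\le\sum t_i^{-1}a_i^*a_i\otimes1\le1,
\qquad\sum c_{ik}c_{ik}^*\le\sum a_ia_i^*\otimes1\le1 .
\]
Pairing them with $x_{ik}=b_i\otimes d^{1/2}w_{ik}d^{1/2}$, we obtain
\[
\delta\Big|\sum\tr(a_i^*b_i)\Big|\le K\Big\|\sum b_i\otimes f_i\Big\|_1 .
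\]
Thus $(f_i/A)$ satisfies \eqref{emb}.
\end{proof}

\begin{cor}\label{seven}
Suppose that the flow of weights of $M$ is measure preserving, and that
$\|g\wedge T_tg\|\to0$ as $t\to\infty$ for every $g\in Z_*^+$. Let
$S\subset R\oplus C$ be infinite dimensional. If $S^*$ embeds into $M_*$, then
$S$ is completely isomorphic to $R$, $C$, $R\cap C$ or a direct sum of two or
three of these spaces. The hypothesis holds for all semifinite algebras, and also
for some injective factors of type {\rm III}.
\end{cor}

\begin{proof}
Under this hypothesis, return sets are bounded away from $0$ and $\infty$. By
(a) $\Rightarrow$ (b), the sequence $\xi$ associated with $S$ splits into three
parts. On the first, $\sum\xi_i^2<\infty$. On the second,
$\sum\xi_i^{-2}<\infty$. On the third, $\xi$ is bounded above and below. The
corresponding summands of $G(\xi)$ are finite dimensional or completely
isomorphic to $R$, $C$ and $R\cap C$ respectively. This proves the first
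assertion.

The translation flow clearly satisfies the hypothesis. For an example of type
III, take the suspension of the two-sided Markov shift of the simple random walk
on $\bb Z$. Since the walk is irreducible and null recurrent, this flow is
properly ergodic, it preserves an infinite measure, and its unitary group $U_t$
tends weakly to $0$. Hence
$\|g\wedge T_tg\|\le\langle U_tg^{1/2},g^{1/2}\rangle\to0$. By \cite{K} it is the
flow of weights of an injective factor of type III$_0$.
\end{proof}

\begin{rk}
The semifinite case of Corollary \ref{seven} is due to Pisier
\cite[Theorem 6]{P4}. Theorem \ref{graph} leaves one case undecided, namely
finite multiplicities together with a flow that is not measure preserving. There
\eqref{mix} is necessary and (b) is sufficient, but we do not have a criterion.
\end{rk}

\bigskip\bigskip

\centerline{\bf Appendix}

\bigskip

The two remaining implications of Theorem \ref{main} are essentially known. The
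first is due to Haagerup and Musat \cite[\S3]{HM2} for factors with separable
predual. We give a proof for general algebras, based like theirs on \cite{HS}.

\begin{pp}\label{A1}
In Theorem \ref{main}, {\rm(iii)} implies {\rm(iv)}.
\end{pp}

\begin{proof}
Let $\chi$ be an invariant normal state on $Z$. It vanishes on the semifinite
summand, so we may assume that $M$ is of type III. By \cite{HS}, $\chi=\wh d$,
where $d$ is the density of a normal state $\varphi$ on $M$.

Let $\omega$ be the state on the $3\times 3$ matrix algebra $M_3$ whose density is
diagonal, with entries $\omega_1,\omega_2,\omega_3$ proportional to
$1,\frac12,\frac13$. Since $\log2/\log3$ is irrational, the infinite tensor power
of $(M_3,\omega)$ is $R_\infty$. The density $d'$ of $\varphi\otimes\omega$
satisfies
\[
\wh{d'}=\sum_k\omega_k\,T_{1/\omega_k}\chi=\chi .
\]
Choose a row $v=(v_1\ v_2\ v_3)$ over $M$ with $vv^*=1$ and $v^*v=I_3$. The
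isomorphism $a\mapsto v^*av$ of $M$ onto $M\otimes M_3$ carries $\varphi$ to the
state with density $v^*dv$, and $\wh{v^*dv}=\chi$ by Lemma \ref{hat}. We now
compose it with inner automorphisms provided by \eqref{HS}. This gives
isomorphisms $\alpha_j\colon M\to M\otimes M_3$ such that
\[
\|\varphi-(\varphi\otimes\omega)\circ\alpha_j\|<2^{-j}\qquad(j\ge1).
\]

Define isomorphisms $\pi_j\colon M\to M\otimes M_3^{\otimes j}$ by
$\pi_0=\mathrm{id}$ and $\pi_j=(\alpha_j\otimes\mathrm{id})\circ\pi_{j-1}$. The
matrix algebras $B_j=\pi_j^{-1}(1\otimes M_3^{\otimes j})$ increase with $j$. The
states $\varphi_j=(\varphi\otimes\omega^{\otimes j})\circ\pi_j$ satisfy
$\|\varphi_j-\varphi_{j-1}\|<2^{-j}$, so they converge to a normal state $\psi$.
For $l\ge j$, the state $\varphi_l\circ\pi_j^{-1}$ is the product of a state on
$M$ with $\omega^{\otimes j}$. In the limit we get
\[
\psi\circ\pi_j^{-1}=\psi_j\otimes\omega^{\otimes j}
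\]
for some normal state $\psi_j$ on $M$.

Hence the support $e$ of $\psi$ commutes with each $B_j$, and the modular group
of $\psi$ on $eMe$ leaves each $eB_j$ invariant. Let $B$ be the weak closure of
$\bigcup_jeB_j$. The state $\psi$ is faithful on $B$ and equals
$\omega^{\otimes j}$ on $eB_j$, so $B\simeq R_\infty$. Takesaki's theorem
\cite[Theorem IX.4.2]{T} provides the conditional expectation from $eMe$ onto
$B$.
\end{proof}

The second rests on the main result of Junge and Parcet \cite{JP}: if
$1\le p<q\le2$ and $N$ is hyperfinite, then $L_q(N)$ embeds into $L_p(\cl A)$ for
some hyperfinite von Neumann algebra $\cl A$.

\begin{pp}\label{A2}
In Theorem \ref{main}, {\rm(iv)} implies {\rm(v)}.
\end{pp}

\begin{proof}
Corners, and subalgebras with a faithful normal conditional expectation, give
completely isometric inclusions of $L_p$-spaces. It therefore suffices to embed
$L_q(N)$ into $L_p(R_\infty)$.

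By \cite{JP}, or trivially if $q=p$, the space $L_q(N)$ embeds into $L_p(\cl A)$
with $\cl A$ injective. Since $L_q(N)$ is separable, we may pass to a corner and
assume that $\cl A$ has a faithful normal state, with density $d$. The image then
lies in the closure of $\{a_nd^{1/p}\}$ for some sequence $(a_n)$ in $\cl A$. The
subalgebra generated by $1$ and the modular orbits of the $a_n$ has separable
predual and is the range of a faithful normal conditional expectation. So we may
assume that $\cl A$ is injective with separable predual.

By reduction theory and the uniqueness of the injective III$_1$ factor \cite{H},
we have $\cl A\bar\otimes R_\infty\simeq Z(\cl A)\bar\otimes R_\infty$. The
abelian algebra $Z(\cl A)$ is isomorphic to a subalgebra of the hyperfinite
II$_1$ factor, and the tensor product of that factor with $R_\infty$ is
$R_\infty$. Thus $\cl A$ sits in $R_\infty$ with a faithful normal conditional
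expectation, and $L_p(\cl A)$ embeds into $L_p(R_\infty)$.
\end{proof}

\begin{rk}
For $p=1$, the implication (iv) $\Rightarrow$ (i) does not need \cite{JP}. The
flow of $R_\infty$ is trivial, so Theorem \ref{graph} embeds the dual of every
subspace of $R\oplus C$ into $(R_\infty)_*$. The space $OH$ is a subspace of such
a dual \cite[Proposition A1]{P4}.
\end{rk}

\end{document}
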